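\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}

\title{Ancient mean curvature flow on one side of a regular minimal cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ancient mean curvature flows that lie on one side of an arbitrary minimal hypercone with an isolated singularity, and have entropy less than twice its density. If the cone minimizes area on that side, the flow is stationary, and is the cone or a leaf of the Hardt--Simon foliation. If it does not, the flow is the cone until some time and a self-expander afterwards. We assume neither symmetry nor stability of the cone, and neither smoothness nor mean convexity of the flow. This is the parabolic form of the Hardt--Simon theorem, and the quadratic case proves a conjecture of Park. We also treat cylinders over strictly minimizing cones, and deduce a regularity theorem for one-sided flows.
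\end{abstract}

\noindent\textbf{Keywords:} Mean curvature flow, ancient flow, minimal cone, Hardt--Simon foliation

\tableofcontents

\section{Introduction}

A family of hypersurfaces is a mean curvature flow if it moves with normal velocity $\vec H$. Rescaling such a flow near a singularity produces, in the limit, a flow that has existed for all negative times. These ancient flows describe how singularities form and how nearby flows resolve them, so one would like to have a list of them.

An ancient flow of bounded entropy looks self-shrinking at large scales, and it is natural to sort ancient flows by the shrinker they come from. For round cylinders the list is now complete \cite{CHHW,BL}. For compact and asymptotically conical shrinkers, Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} classified the flows that lie on one side of the shrinker, and used the result to perturb singularities away. In all of these works the shrinker is smooth.

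The basic singular shrinkers are minimal cones. They do occur as tangent flows \cite{V,St,Hg}, and the uniqueness of such tangent flows was studied recently in \cite{FH}. Their time independent theory goes back to Hardt and Simon \cite{HS}, who showed that each side of a regular area minimizing hypercone contains exactly one minimizing hypersurface up to dilation. Liu \cite{Liu} extended this to cones that minimize on one side. Simon \cite{Si} and Edelen--Sz\'ekelyhidi \cite{ES} proved the corresponding Liouville theorem for cylinders over strictly minimizing, strictly stable cones.

The parabolic theory was started by Park \cite{P}, for quadratic cones in ambient dimension at least $10$. He proved that a smooth ancient flow which is asymptotic to the cone and lies on one side of it has the same leading asymptotics as a Hardt--Simon leaf, and that it is a leaf if it is mean convex. He conjectured that mean convexity is unnecessary, and pointed to general regular cones and more singular shrinkers as the wider setting of the question. Related Liouville theorems for the supercritical semilinear heat equation are in \cite{PY,So}.

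In this paper we solve the one-sided problem for every regular minimal hypercone. Let $\Sigma\subset\R^{n+1}$, $n\ge3$, be the cone over a smooth closed embedded minimal hypersurface of $\mathbf S^n$ which is not an equator. Let $\Theta$ be its density at the origin, and let $E$ be one of the two components of $\R^{n+1}\setminus\Sigma$. If $\Sigma$ minimizes area in $\overline E$, then $E$ is foliated by the dilations of a smooth minimal hypersurface $S$, the Hardt--Simon leaf \cite{HS,Liu}. If not, then $E$ is foliated by the dilations of a smooth self-expander $\Gamma$ \cite{Di} (see also \cite{Wa}).

For $k\ge0$ and $T\le\infty$, we consider flows $\M=(\mu_t)_{t<T}$ of hypersurfaces in $\R^{n+1}\times\R^k$ which satisfy the following assumptions:
\begin{enumerate}[label=(A\arabic*)]
\item $\M$ is a nonzero, unit regular, cyclic, integral Brakke flow.
\item Each $\mu_t$ is supported in $\overline E\times\R^k$.
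\item The entropy of $\M$ is less than $2\Theta$.
\end{enumerate}
Assumption (A1) holds for smooth properly embedded flows and for their nonzero limits. We write $[N]$ for the area measure of a hypersurface $N$. Our main result is the following.

\begin{theorem}\label{main}
Let $k=0$, and let $\M$ satisfy (A1)--(A3).
\begin{enumerate}[label=(\alph*)]
\item If $\Sigma$ minimizes area in $\overline E$, then $\M$ is stationary. Either $\mu_t\equiv[\Sigma]$, or $\mu_t\equiv[\lambda S]$ for some $\lambda>0$.
\item Otherwise there is $T_*\in(-\infty,T]$ such that $\mu_t=[\Sigma]$ for $t<T_*$, and $\mu_t=[\sqrt{t-T_*}\,\Gamma]$ for $T_*<t<T$.
\end{enumerate}
\end{theorem}

\begin{remark}
All the listed flows satisfy (A1)--(A3). The union of two leaves shows that the constant $2\Theta$ cannot be increased.
\end{remark}

\begin{corollary}\label{park}
Let $(M_t)_{t<0}$ be a smooth, properly embedded mean curvature flow in $\overline E$ whose tangent flow at infinity is $\Sigma$ with multiplicity one. Then $\Sigma$ minimizes area in $\overline E$, and $M_t\equiv\lambda S$ for some $\lambda>0$. In particular, the conjecture in \cite[Remark 1.4]{P} is true.
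\end{corollary}

Our second result concerns cones with nonisolated singularities. The leaf $S$ approaches $\Sigma$ at a rate $|x|^\gamma$, possibly with a logarithmic factor, for an exponent $\gamma<0$ recalled in section \ref{sec:cone}.

\begin{theorem}\label{cyl}
Let $k\ge0$. Suppose that $\Sigma$ minimizes area in $\overline E$ and that $\gamma>-n/2$. Then every flow satisfying (A1)--(A3) is stationary, and is $[\Sigma\times\R^k]$ or $[\lambda S\times\R^k]$ for some $\lambda>0$.
\end{theorem}

\begin{remark}
The condition $\gamma>-n/2$ holds for every strictly minimizing cone, whether or not it is strictly stable, and it always holds when $n=7$. Thus theorem \ref{cyl} contains the Liouville theorem of \cite{ES} as a time independent case. Theorem \ref{main} removes the condition when $k=0$. We have not removed it when $k\ge1$.
\end{remark}

The classification has a local consequence, which involves no ancient flow and no closeness assumption.

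\begin{corollary}\label{reg}
Let $\Sigma,E,k$ be as in theorem \ref{main}(a) or theorem \ref{cyl}. There is $C$, and for each $\epsilon>0$ there is $r_0>0$, such that the following holds. Let $\M$ be a unit regular, cyclic, integral Brakke flow in $B_2\times(-1,1)$, supported in $\overline E\times\R^k$, whose area ratios in all balls contained in $B_2$ are at most $2\Theta-\epsilon$. Then every point $(x,y,t)$ of its support with $|(x,y)|\le1$, $|t|\le\frac12$ and $0<|x|\le r_0$ is a regular point of multiplicity one, and the curvature there is at most $C/|x|$.
\end{corollary}

Let us describe the ideas of the proof. We do not use the spectral analysis of \cite{P}. Instead we study the function $\Lambda$ which equals $\lambda$ on $\lambda S$, restricted to the support of the flow, and show that it is constant. To first order, $\log\Lambda$ solves a heat equation on the leaves with weight $(x\cdot\nu)^2$. This weighted space has effective dimension $N=n+2\gamma$ in the $x$ directions.

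A compactness argument first gives a Harnack inequality for $\Lambda$ with a polynomial loss near the singular set. When $N>0$, we remove the loss with a barrier defined on a thin region that pinches down to the singular set, as in a Carleson estimate. The result is a scale invariant Harnack inequality for arbitrary one-sided Brakke flows (proposition \ref{harnack}), and theorem \ref{cyl} follows.

When $N\le0$, the weight concentrates at the neck of the leaf, and this barrier no longer exists. Here we show that any separation of the flow from the cone opens the neck at a later time, and that an open neck cannot close again when $N<0$. These facts force each time slice to approach the cone quickly at spatial infinity. The foliation then calibrates the time slice, and the entropy bound forces equality in the calibration.

Several ingredients have precedents. Barriers built over Hardt--Simon leaves are due to Sz\'ekelyhidi \cite{Sz} and were used in \cite{ES}; lemma \ref{psi} is a variant of \cite[Proposition 2.8]{Sz}. The combination of compactness, an entropy bound and the strong maximum principle appears in \cite[Proposition 3.4]{P}. Comparing Gaussian areas through a calibration is the idea behind the inner outer estimates of \cite{ADS,P}.

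Section \ref{sec:prelim} collects preliminaries, and section \ref{sec:rough} proves the rough Harnack estimate. Sections \ref{sec:slow} and \ref{sec:fast} treat the cases $N>0$ and $N\le0$. Section \ref{sec:non} treats non-minimizing sides and proves the corollaries. The two computational lemmas behind our barriers are proved in section \ref{sec:bar}.

\section{Preliminaries}\label{sec:prelim}

We write $z=(x,y)\in\R^{n+1}\times\R^k$, $r=|x|$, $X=(z,t)$, $\Sigma_k=\Sigma\times\R^k$ and $E_k=E\times\R^k$. The set $\{r=0\}$ is called the axis. The link of $\Sigma$ is connected by Frankel's theorem, so the regular part of $\Sigma_k$ is connected. Unless stated otherwise, positive constants $c,C$ depend only on $\Sigma,E,k$.

\subsection{Integral Brakke flow}

We refer to \cite{I1} for Brakke flows. The spacetime support $Z$ of a flow is the closed set of points of Gaussian density at least one, and $Z_t$ is its time slice. A flow is unit regular if it is smooth with multiplicity one in a spacetime neighborhood of each point of density one. It is cyclic if, for almost every $t$, the set where $\mu_t$ has odd multiplicity is the reduced boundary of a set of locally finite perimeter \cite{W2}. Cyclicity is used only at the end of section \ref{sec:fast}. We use the following standard facts.

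\begin{enumerate}[label=(B\arabic*)]
\item (Compactness and regularity \cite{I1,W1,W2,SW}.) Flows with uniformly bounded area ratios subconverge. Unit regularity and cyclicity pass to the limit, and limits of points of the supports lie in the support of the limit. Unit regular flows converge smoothly near regular multiplicity one points of the limit. In particular, suppose unit regular flows with bounded entropy are defined beyond $t=0$ and converge to $[\Sigma_k]$ for $t<0$. Then on each compact subset of $\{r>0,\ t\le0\}$ they are eventually multiplicity one normal graphs over $\Sigma_k$, which tend to zero smoothly.

\item (Monotonicity \cite{Hu,I1}.) Tangent flows at a point, or at infinity, are generated by integral varifolds that are stationary for the Gaussian area. The entropy of an ancient flow is the Gaussian area of any tangent flow at infinity. If the density at $X$ equals the entropy, the flow agrees with its tangent flow at $X$ at all earlier times.

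\item (Maximum principle \cite{I1,AS}.) For a smooth function $F$ on spacetime, set
\[
\PP[F]=F_t-\Delta F+D^2F(\n,\n),\qquad \n=\nabla F/|\nabla F|.
\]
If the restriction of $F$ to $Z\cap\{t\le t(X)\}$ has a local minimum at $X$, then $\PP[F]\le0$ at $X$. At a local maximum, $\PP[F]\ge0$. If $\nabla F(X)=0$, this holds for some $\n$ with $|\n|\le1$.

Every point of $Z$ is a limit of points of $Z$ at strictly earlier times. Hence at a first time when an inequality $F>0$ fails on $Z$, we have $F=0$ at the points of failure, and these are local minima.

\item (Constancy.) Suppose that on a time interval $Z$ is contained in a smooth connected flow $N_t$, or in the stationary flow $N_t\equiv\Sigma_k$. Then $\mu_t=j(t)[N_t]$ for almost every $t$, where $j$ is integer valued and nonincreasing. If the flow is unit regular, $j$ cannot jump from $1$ to $0$.
\end{enumerate}

\subsection{Regular minimal cone}\label{sec:cone}

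In the rest of section \ref{sec:prelim}, we suppose that $\Sigma$ minimizes area in $\overline E$. Let $\ell_1<0$ be the lowest eigenvalue of $-\Delta-|A|^2$ on the link, and let $\varphi>0$ be an eigenfunction. Since $\Sigma$ is stable, the roots $\gamma_-\le\gamma_+<0$ of $\gamma(\gamma+n-2)=\ell_1$ are real. The functions $r^{\gamma_\pm}\varphi$ are Jacobi fields on $\Sigma$.

By \cite[Theorem 2.1 and (1.9)]{HS} and \cite{Liu}, there is a smooth, properly embedded minimal hypersurface $S\subset E$ with $\dist(0,S)=1$ which meets each ray of $E$ once and transversally. Outside a compact set, $S$ is the normal graph of a function $u_S>0$ over $\Sigma$, and
\begin{equation}\label{asym}
u_S(Rx)/g_0(R)\to r^\gamma\varphi\quad\text{in }C^\infty_{loc}(\Sigma\setminus\{0\})\quad\text{as }R\to\infty .
\end{equation}
Here $\gamma\in\{\gamma_-,\gamma_+\}$, and $g_0(R)=cR^\gamma$ or $g_0(R)=cR^\gamma\log R$. The logarithm can occur only if $\gamma_-=\gamma_+$. We set
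\[
\alpha=1-\gamma>1,\qquad N=n+2\gamma .
\]
If $\Sigma$ is strictly minimizing, then $\gamma=\gamma_+\ge-(n-2)/2$ by \cite[Theorem 3.2]{HS}. If $n=7$, then Simons' bound $\ell_1\le-(n-1)$ \cite{Sim} gives $\gamma\ge-3$. In both cases $N>0$.

Define $\Lambda=\lambda$ on $\lambda S\times\R^k$, and $\Lambda=0$ on $\Sigma_k$. This function is continuous, homogeneous of degree one, and at most $r$. On $E_k$ we put
\[
h=\log\Lambda,\qquad \sigma=\Lambda/r\in(0,1],\qquad d=\dist(\cdot,\Sigma_k).
\]
Let $\nu$ be the unit normal of the leaves $\lambda S\times\R^k$, oriented so that $w=x\cdot\nu>0$, and let $\nabla^T$ be the gradient along the leaves. The field $\nu$ is divergence free, and extends continuously to the regular part of $\Sigma_k$ as the normal pointing into $E_k$. Since $w$ is homogeneous of degree one,
\[
b:=\partial_\nu w=1-x\cdot\nabla^T\log w .
\]
On the end of $S$, the function $w$ equals $u_S-r\partial_ru_S$ to leading order. Thus \eqref{asym} and scaling give
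\begin{equation}\label{leaf}
|A_{\lambda S}|+|\nabla^T\log w|\le C/r,\qquad w\le C\Lambda,\qquad cd\le w\le Cd .
\end{equation}
They also show that
\[
\omega:=|b-\alpha|+w/r\quad\text{is bounded, and tends to }0\text{ as }\sigma\to0,
\]
and that
\begin{equation}\label{dsigma}
d/r\ \text{ is comparable to }\sigma^\alpha,\text{ or to }\sigma^\alpha\log(e/\sigma)\text{ in the logarithmic case.}
\end{equation}

\subsection{Barriers}

Our barriers are level sets of functions $h-f$. The relevant linear operator acts along the leaves:
\[
\D f=\Delta_{\rm leaf}f+2\nabla^T\log w\cdot\nabla^Tf .
\]
The next two lemmas are proved in section \ref{sec:bar}.

\begin{lemma}\label{formula}
Let $f$ be smooth near a point of $E_k\times\R$, and let $q=w|\nabla f|$. Then
\begin{equation}\label{F1}
\PP[h-f]=\D f-f_t+b|\nabla^Tf|^2+O\Big(\big(q+\tfrac wr\big)|\nabla f|^2+q|D^2f|\Big).
\end{equation}
If $f=\alpha^{-1}\log V$ and $r|\nabla V|+r^2|D^2V|\le\vartheta V$ with $\vartheta\le C_0$, then
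\begin{equation}\label{F2}
\alpha V\,\PP[h-f]=\D V-V_t+O(\omega\vartheta^2r^{-2}V),
\end{equation}
with a constant that also depends on $C_0$. Finally, for each fixed $\beta$,
\begin{equation}\label{F3}
\D r^\beta=\beta r^{\beta-2}\big(\beta+N-2+O(\omega)\big).
\end{equation}
\end{lemma}

\begin{lemma}\label{psi}
For each $m>\max(0,2-N)$ there is a smooth function $\psi(x)$ on $E$, homogeneous of degree $m$, such that
\[
\psi\ge cr^m,\qquad |D^j\psi|\le Cr^{m-j}\ \ (j=0,1,2),\qquad \D\psi\ge cr^{m-2}.
\]
\end{lemma}

\section{Rough Harnack estimate}\label{sec:rough}

In this section we identify the tangent flow at infinity, show that a flow which touches the cone has always been the cone, and derive two first estimates for $\Lambda$. The first two statements hold whether or not $\Sigma$ is minimizing.

\begin{lemma}\label{frankel}
Let $V$ be a nonzero integral varifold of codimension one, stationary for the Gaussian area and supported in $\overline{E_k}$, with entropy less than $2\Theta$. Then $V=[\Sigma_k]$.
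\end{lemma}

\begin{proof}[Proof of lemma \ref{frankel}]
Any two nonzero varifolds of codimension one that are stationary for the Gaussian area have intersecting supports; this is the Frankel property in \cite{CCMS}. By Ilmanen's strong maximum principle \cite{I2}, the intersection has positive $\mathcal H^{n+k-2}$ measure. The axis has dimension $k<n+k-2$, so $\operatorname{spt}V$ meets the regular part of $\Sigma_k$. By the Solomon--White theorem \cite{SoW}, a stationary varifold that touches a connected smooth minimal hypersurface from one side contains it in its support. Since $V$ is integral, we get $V\ge[\Sigma_k]$.

If $V-[\Sigma_k]$ were nonzero, the same argument would apply to it. This would give $V\ge2[\Sigma_k]$, contrary to the entropy bound.
\end{proof}

\begin{proposition}\label{rigid}
Let $\M$ be a nonzero ancient integral Brakke flow satisfying (A2) and (A3). Then its tangent flow at infinity is $[\Sigma_k]$, and its entropy is $\Theta$. If $Z_{t_0}$ meets $\Sigma_k$, then $\mu_t=[\Sigma_k]$ for all $t<t_0$.
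\end{proposition}

Unit regularity is not assumed here. We may therefore extend $\M$ by zero, and $t_0$ may be its final time.

\begin{proof}[Proof of proposition \ref{rigid}]
The first assertion follows from (B2) and lemma \ref{frankel}. If $Z_{t_0}$ contains a point of the axis, the tangent flow at that point is also $[\Sigma_k]$. The density there equals the entropy, and (B2) gives the second assertion.

Suppose now that $Z_{t_0}$ contains a regular point $p$ of $\Sigma_k$. It suffices to show that $\Sigma_k\subset Z_t$ for all $t<t_0$, since the previous case then applies at each such time. If this fails, there are $t_1<t_0$ and a regular point $p_1\notin Z_{t_1}$.

Let $U$ be a smooth connected domain with compact closure in the regular part of $\Sigma_k$, containing $p$ and $p_1$. Let $\phi$ solve the heat equation on $U\times[t_1,t_0]$, with zero boundary values, starting from a nonnegative bump function supported so close to $p_1$ that its support misses $Z_{t_1}$. Put $f=\phi-\delta(1+t-t_1)$, with $\delta>0$ so small that $f(p,t_0)>0$. Extend $f$ constantly along normals to a thin tube over $\overline U$, and let $s$ be the signed distance from $\Sigma_k$, positive in $E_k$.

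For small $\epsilon>0$, the function $F=s-\epsilon f$ is positive on the part of $Z$ in the parabolic boundary of the tube, and it is negative at $(p,t_0)$. At a first zero of $F$ on $Z$ we have $0\le s=O(\epsilon)$, so $\Delta s\le0$ and $D^2s(\n,\n)=O(\epsilon^2)$. Hence $\PP[F]\ge\epsilon\delta-O(\epsilon^2)>0$ there, contradicting (B3).
\end{proof}

From now until the end of section \ref{sec:fast}, $\Sigma$ minimizes area in $\overline E$, and $\M$ satisfies (A1)--(A3). Any time before $T$ can be moved to $0$, so we assume $T>0$ and only need to identify the flow for $t\le0$.

The next lemma transfers a bound for $\Lambda$ from a backward paraboloid to its exterior.

\begin{lemma}\label{growth}
There is $K_0\ge2$ with the following property. Let $B,T_0>0$, $\theta\in[0,1]$, and
\[
\Omega=\{t\le-T_0,\ |z|^2\le K_0|t|\}.
\]
If $\Lambda\le B|t|^\theta$ on $Z\cap\partial\Omega$, then $\Lambda\le B(K_0T_0+|z|^2)^\theta$ on $(Z\cap\{t\le0\})\setminus\Omega$.
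\end{lemma}

\begin{proof}[Proof of lemma \ref{growth}]
Let $G=|z|^2+\frac{K_0}2(t+T_0)$, and let $\Omega'$ be the closure of $\{t\le0\}\setminus\Omega$. On $\Omega'$ we have $G\ge|z|^2/2$ and $T_0+G\le K_0T_0+|z|^2$. On $\partial\Omega$ we have $T_0+G\ge|t|$. For $\epsilon>0$, put
\[
\Phi=\Phi(G)=B(T_0+G)^\theta+\epsilon G,\qquad f=\log\Phi .
\]
Since $G\Phi'\le\Phi$ and $G|\Phi''|\le\Phi'$, on $\Omega'$ we have
\[
q\le4,\qquad |\nabla f|^2+|D^2f|+|\D f|\le C\Phi'/\Phi,\qquad f_t=\tfrac{K_0}2\Phi'/\Phi .
\]
For the drift term of $\D f$ we used \eqref{leaf} and $|\nabla_xf|=2r\Phi'/\Phi$. By \eqref{F1}, $\PP[h-f]<0$ if $K_0$ is large.

The set $Z\cap\Omega'\cap\{\Lambda\ge\Phi\}$ is compact, because $\Lambda\le r$. If $\Lambda>\Phi$ somewhere on $Z\cap\Omega'$, then $h-f$ attains a positive maximum away from $\partial\Omega$, which contradicts (B3). Now let $\epsilon\to0$.
\end{proof}

Suppose that $Z$ meets $\Sigma_k$ at some time. By proposition \ref{rigid}, lemma \ref{growth} applies with $\theta=0$, large $T_0$, and every $B>0$. So $Z$ lies in $\Sigma_k$, and (B4) gives $\mu_t\equiv[\Sigma_k]$. \emph{We may therefore assume, until the end of section \ref{sec:fast}, that $Z$ never meets $\Sigma_k$.}

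\begin{proposition}\label{rough}
There is $A>0$, and for each $K\ge1$ there is $C_K$, both independent of $\M$, such that the following holds. If $X,X'\in Z$ satisfy $t'-t=R^2>0$ and $r,r',|y-y'|\le KR$, then
\[
\sigma(X)\le C_K\Big(\frac{R^2}{rr'}\Big)^A\sigma(X').
\]
\end{proposition}

\begin{proof}[Proof of proposition \ref{rough}]
For a point $P=(z,t)$ off the axis with $z\in\Sigma_k\cup Z_t$, define
\[
\delta(P)=\min\big\{1,\ r^{-1}\big(\dist(z,\Sigma_k)+\dist(z,Z_t)\big)\big\}.
\]
We first claim that $\delta(P)\le C_K\delta(P')$ whenever $t'-t=R^2$, $|y-y'|\le KR$ and $R/K\le r,r'\le KR$.

If not, there are flows $\M_i$ and points with $\delta(P_i)>i\,\delta(P_i')$. We normalize so that $R=1$, $y'=0$ and $t'=0$. Then $\delta(P_i')\to0$, so any limit flow touches $\Sigma_k$ at time $0$. The limit has entropy at most $\Theta$, and by proposition \ref{rigid} it equals $[\Sigma_k]$ for $t<0$. By (B1), on compact subsets of $\{r>0,\ t\le0\}$ the flows $\M_i$ are graphs of positive functions $u_i$ which tend to zero smoothly. These solve linear parabolic equations whose coefficients converge to those of $u_t=\Delta u+|A_{\Sigma_k}|^2u$. The numbers $\delta(P_i)$ and $\delta(P_i')$ are comparable to the values of $u_i$ at the projections of the two points. The linear Harnack inequality now gives a contradiction, and the claim follows.

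Next, fix a unit vector $p\in\Sigma$, and for $j\ge0$ put
\[
P_j=\big(2^{-j}Rp,\ y,\ t+\tfrac134^{-j}R^2\big),\qquad P_j'=\big(2^{-j}Rp,\ y',\ t'-\tfrac134^{-j}R^2\big).
\]
Let $J,J'\ge0$ be the least integers with $2^{-J}R\le r$ and $2^{-J'}R\le r'$. Apply the claim along the chain
\[
X,\ P_J,\dots,P_0,\ P_0',\dots,P'_{J'},\ X'.
\]
All but three steps use the claim with $K=2$. Hence $\delta(X)\le B\delta(X')$, where $B=C_K(R^2/(rr'))^A$, and we may enlarge $C_K$ so that $B\ge1$.

On $Z$ we have $\delta=d/r$. If $\sigma(X)\ge\sigma(X')$, then \eqref{dsigma} and $\alpha>1$ give $\sigma(X)/\sigma(X')\le C\delta(X)/\delta(X')\le CB$. Otherwise there is nothing to prove.
\end{proof}

\section{Uniqueness in the slow decay case}\label{sec:slow}

In this section we assume $N>0$ and prove theorem \ref{cyl}. Let $\psi$ be the function from lemma \ref{psi} with $m=2$. We first remove the polynomial loss in proposition \ref{rough}.

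\begin{lemma}\label{carleson}
There is $\kappa\in(0,1)$ such that the following holds. For each $X\in Z$ with $y=0$, $t=0$ and $r\le\kappa$, there are points $X_\pm\in Z\cap\{r\le1,\ |y|\le1,\ -1\le t\le0\}$ such that
\[
c\,\Lambda(X_-)\,r(X_-)^{-A-1}\le\Lambda(X)\le C\,\Lambda(X_+)\,r(X_+)^{A+1}.
\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{carleson}]
Put
\[
\varrho=\kappa(1-|y|^2+t),\qquad Q=\{t\le0,\ r\le\varrho\},\qquad g=(A+1)\log\varrho+\kappa\psi/\varrho^2 .
\]
On $Q$ we have $\varrho\le\kappa$, and hence $|\nabla\varrho|^2+\varrho|D^2\varrho|+\varrho|\varrho_t|\le C\kappa^2$. It follows that
\[
|\nabla g|\le C\kappa/\varrho,\qquad |D^2g|\le C\kappa/\varrho^2,\qquad |g_t|+|\Delta_yg|\le C\kappa^2/\varrho^2,
\]
where $C$ does not depend on $\kappa$. Also $\D g=\kappa\varrho^{-2}\D\psi+\Delta_yg$, and $w|\nabla g|\le C\kappa$. By \eqref{F1},
\[
\PP[h-g]\ge(c\kappa-C\kappa^2)\varrho^{-2},\qquad \PP[h+g]\le-(c\kappa-C\kappa^2)\varrho^{-2}.
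\]
We fix $\kappa$ so that $c\kappa-C\kappa^2>0$.

The set $Z\cap Q$ is compact and contains $X$. It misses $\Sigma_k$, so $\Lambda$ and $\varrho$ are positive on it. By (B3), the minimum of $h-g$ and the maximum of $h+g$ on $Z\cap Q$ are attained at points $X_-$ and $X_+$ where $r=\varrho$. At these points $g=(A+1)\log r+O(1)$, while $g(X)=O(1)$. This proves the lemma.
\end{proof}

\begin{proposition}[Harnack inequality]\label{harnack}
If $X,X'\in Z$ satisfy $t'-t=R^2>0$ and $r,r',|y-y'|\le KR$, then $\Lambda(X)\le C_K\Lambda(X')$.
\end{proposition}

\begin{proof}[Proof of proposition \ref{harnack}]
Rescale so that $R^2=2$. After translations in $y$ and $t$, lemma \ref{carleson} gives a point $X_+$ for $X$ and a point $X'_-$ for $X'$. If $r>\kappa$ we simply take $X_+=X$, and if $r'>\kappa$ we take $X'_-=X'$. The time from $X_+$ to $X_-'$ lies in $[1,3]$, so proposition \ref{rough} gives
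\[
\Lambda(X_+)\,r(X_+)^{A+1}\le C_K\,\Lambda(X'_-)\,r(X'_-)^{-A-1}.
\]
Combining this with lemma \ref{carleson} proves the result.
\end{proof}

\begin{proof}[Proof of theorem \ref{cyl}]
Let $\lambda_-$ and $\lambda_+$ be the infimum and supremum of $\Lambda$ on $Z\cap\{t\le0\}$. Fix any point $X'$ of this set. If $T_0$ is large, proposition \ref{harnack} gives $\Lambda\le C\Lambda(X')$ on $Z\cap\Omega$, where $\Omega$ is as in lemma \ref{growth} and $C$ does not depend on $X'$. That lemma, with $\theta=0$, extends the bound to $Z\cap\{t\le0\}$. Hence
\[
0<\lambda_-\le\lambda_+<\infty .
\]
Suppose for a contradiction that $\lambda_-<\lambda_+$.

Let $\M_R$ be the parabolic rescaling of $\M$ by $1/R$. By proposition \ref{rigid} and (B1), on compact subsets of $\{r>0,\ t\le0\}$ it is the graph of a function $u_R$ when $R$ is large. This graph lies between the leaves with parameters $\lambda_\pm/R$. By \eqref{asym}, the graph function of $(\lambda/R)S$, multiplied by $R/g_0(R)$, converges to $\lambda^\alpha J$, where $J=r^\gamma\varphi$. By interior estimates, $Ru_R/g_0(R)$ converges smoothly along a sequence $R_i\to\infty$ to a function $U$ with
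\[
U_t=\Delta U+|A_{\Sigma_k}|^2U,\qquad \lambda_-^\alpha J\le U\le\lambda_+^\alpha J .
\]
At a given point at time $-2$, at least one of these two inequalities is strict. By the strong maximum principle, that inequality is strict everywhere for $-2<t\le0$.

To carry this improvement to the axis, let $\psi\le C_1r^2$, and define
\[
g=\eta\Big(\kappa^{-2}\psi+1-(C_1+2)(|y|^2-t)\Big)\quad\text{on}\quad Q=\{r\le\kappa,\ t\le0,\ |y|^2-t\le1\}.
\]
Then $\D g-g_t\ge\eta(c\kappa^{-2}-C)$, and the remaining terms in \eqref{F1} are $O(\eta^2\kappa^{-2})$. We fix a small $\kappa$. For all small $\eta>0$ we then have $\PP[h-g]>0>\PP[h+g]$ on $Q\cap E_k$. Moreover, $g<0$ where $|y|^2-t=1$, and $g\le(C_1+1)\eta$ on $Q$.

Suppose that $U>\lambda_-^\alpha J$ for $t>-2$. Then there is $\epsilon>0$ such that, for large $i$, we have $h\ge\log(\lambda_-/R_i)+\epsilon$ on the part of $\M_{R_i}$ in $Q\cap\{r=\kappa\}$. Choose $\eta\le\epsilon/(C_1+1)$. Then $h-g\ge\log(\lambda_-/R_i)$ on the part of $\M_{R_i}$ in the parabolic boundary of $Q$, and by (B3) the same holds in all of $Q$.

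Each fixed $X\in Z\cap\{t\le0\}$ is rescaled to points which tend to the spacetime origin, and near the origin $g\ge\eta/2$. Hence $\Lambda(X)\ge e^{\eta/2}\lambda_-$ for all such $X$, contrary to the definition of $\lambda_-$. If instead $U<\lambda_+^\alpha J$ for $t>-2$, the same argument with $h+g$ gives $\Lambda\le e^{-\eta/2}\lambda_+$, again a contradiction.

Thus $Z\cap\{t\le0\}$ lies in a single leaf. The leaf has entropy $\Theta$, so (A3) and (B4) show that $\M$ is this leaf with multiplicity one.
\end{proof}

\section{Uniqueness in the fast decay case}\label{sec:fast}

In this section we assume $k=0$ and $N\le0$, and complete the proof of theorem \ref{main}(a). Here $\gamma=\gamma_-<\gamma_+$, and there is no logarithm in \eqref{asym}. Put
\[
\tau=\gamma_+-\gamma_-=2-N\ge2,\qquad m=\tau+\tfrac12 .
\]
Since $\alpha-\tau=1-\gamma_+>1$, we have $2<m<\alpha$. Let $\psi$ be the function from lemma \ref{psi} for this $m$.

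By proposition \ref{rigid} and (B1), each $\mu_t$ is a multiplicity one graph over $\Sigma$ outside a large ball. In particular, the neck size
\[
\rho(t)=\dist(0,Z_t)
\]
is finite and positive. Our first lemma says that separation from the cone opens the neck later on.

\begin{lemma}\label{feed}
Let $X=(x,t)\in Z$, and suppose that $t'=t+r^2/K_0\le0$. Then
\[
\Lambda(X)^\alpha\le C\,r^{m-2}\rho(t')^{\alpha-m+2}.
\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{feed}]
The inequality is scale invariant. We rescale and translate in time so that $X$ has time $-1$ and $t'=1$. Then $\Lambda(X)\le r(X)=\sqrt{2K_0}$. By proposition \ref{rough},
\begin{equation}\label{lateral}
\Lambda\ge c\,\Lambda(X)\,r^{A+1}\quad\text{on }Z\cap\{r\le1,\ 0\le t\le1\}.
\end{equation}
Let $\kappa,\epsilon_0>0$ be small, and put $\epsilon=\epsilon_0\Lambda(X)$. For $0<t\le1$, define functions of $t$ by
\[
\varrho=\kappa t,\qquad s^{\alpha-m+2}=(\epsilon\varrho^A)^\alpha,\qquad \lambda=s\varrho,\qquad \xi=s^2\lambda^{\alpha-m},
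\]
and let $V=\lambda^\alpha+\xi\psi$. The function $s$ is uniformly small when $\epsilon_0$ is small, and
\begin{equation}\label{ids}
\xi\varrho^m=(\epsilon\varrho^{A+1})^\alpha,\qquad \lambda^\alpha=s^{m-2}\xi\varrho^m=\xi\lambda^{m-2}\varrho^2 .
\end{equation}

We claim that $\Lambda^\alpha>V$ on $Z\cap\{r\le\varrho,\ 0<t\le1\}$. This set contains no points with $t$ near $0$, because $Z$ misses the origin. Where $r=\varrho$, the claim follows from \eqref{lateral} and \eqref{ids} if $\epsilon_0$ is small. At a first point of failure we therefore have $\Lambda^\alpha=V$ and $\lambda\le\Lambda\le r<\varrho$. By \eqref{ids}, $V\le C\varrho^2\xi r^{m-2}$ there. Both $\lambda$ and $\xi$ are multiples of fixed powers of $t$, so
\[
V_t\le CV/t\le C\kappa^2V/\varrho^2\le C\kappa^2\xi r^{m-2},\qquad \D V\ge c\,\xi r^{m-2}.
\]
We may use \eqref{F2} with $\vartheta=C\xi r^m/V$, which is bounded because $\psi\ge cr^m$. With $f=\alpha^{-1}\log V$, this gives
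\[
\alpha V\,\PP[h-f]\ge(c-C\kappa^2-C\omega\vartheta)\,\xi r^{m-2}.
\]

It remains to see that $\omega\vartheta$ is small. If $r/\lambda\le s^{-1/m}$, then $\vartheta\le Cs^2(r/\lambda)^m\le Cs$. Otherwise
\[
\sigma^\alpha=V/r^\alpha\le(\lambda/r)^\alpha+Cs^2(\lambda/r)^{\alpha-m}\le s^{\alpha/m}+Cs^2,
\]
so $\omega$ is small. Choosing first $\kappa$ and then $\epsilon_0$ small, we get $\PP[h-f]>0$. This contradicts (B3) and proves the claim.

At time $1$, the claim and $r\ge\Lambda$ give $\rho(1)\ge\lambda(1)=c\,\Lambda(X)^{\alpha/(\alpha-m+2)}$, as required.
\end{proof}

The second lemma says that an open neck stays open.

\begin{lemma}\label{persist}
If $\tau>2$, then $\rho(t')\ge c\rho(t)$ whenever $t<t'<T$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{persist}]
Normalize so that the earlier time is $0$ and $\rho(0)=1$. Fix $\beta\in(2,\tau)$, and for constants $\kappa,\lambda_0,C_1$ to be chosen, put
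\[
\varrho=\sqrt{1+\kappa t},\qquad \zeta=1-(r/\varrho)^\beta,\qquad \lambda(t)=\lambda_0\exp\Big(-C_1\int_0^t\varrho^{-\beta}\Big).
\]
Since $\beta>2$, the function $\lambda$ has a positive lower bound. We claim that $\Lambda>\lambda\zeta^2$ on $Z\cap\{t\ge0,\ r\le\varrho\}$. This proves the lemma, since points of $Z$ with $t\ge0$ and $r\le\frac12$ then satisfy $r\ge\Lambda\ge\lambda/2$.

The claim holds where $r=\varrho$, and hence also at $t=0$. At a first point of failure, we have $\Lambda=\lambda\zeta^2$ and $\zeta>0$. Let $f=\log\lambda+2\log\zeta$ and $\xi=r^{\beta-2}\varrho^{-\beta}$. Then
\[
|\nabla f|=2\beta\xi r/\zeta,\qquad |D^2f|\le C(\xi/\zeta+|\nabla f|^2),\qquad 0\le\zeta_t\le\beta\kappa\xi .
\]
By \eqref{leaf}, $q\le C\Lambda|\nabla f|\le C\lambda_0$. Thus \eqref{F1} reads
\[
\PP[h-f]=C_1\varrho^{-\beta}+\frac{2(\D\zeta-\zeta_t)}{\zeta}+\big(b-\tfrac12\big)|\nabla^Tf|^2+O\Big(\big(\lambda_0+\tfrac wr\big)|\nabla f|^2+\lambda_0\frac\xi\zeta\Big).
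\]

Suppose first that $\sigma\le\sigma_0$, where $\sigma_0$ is a small constant. Then $\D\zeta\ge c\xi$ by \eqref{F3} and $\beta<\tau$. Also $b\ge1$, the ratio $w/r$ is small, and $|\nabla^Tf|^2=(1-w^2/r^2)|\nabla f|^2$. So $\PP[h-f]>0$, provided that $\kappa$ and $\lambda_0$ are small.

Suppose next that $\sigma>\sigma_0$. Then $r\le\lambda_0/\sigma_0\le\frac12$ for small $\lambda_0$, so $\zeta\ge\frac34$ and $\xi\le\varrho^{-\beta}$. All terms except the first are $O(\varrho^{-\beta})$, and $\PP[h-f]>0$ if $C_1$ is large. In both cases we contradict (B3).
\end{proof}

We now combine the two lemmas to control the time slices at spatial infinity.

\begin{proposition}\label{decay}
For each $T_0>0$ there is $C$, depending also on $\M$ and $T_0$, such that
\[
\Lambda^\alpha\le C(1+r)^{\tau/4}\quad\text{on }Z\cap\{-T_0<t\le0\}.
\]
\end{proposition}

\begin{proof}[Proof of proposition \ref{decay}]
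Let $\Omega$ be as in lemma \ref{growth}. Lemma \ref{feed} with $t'=0$ gives $\Lambda^\alpha\le Cr^{m-2}$ on $Z\cap\{r^2=-K_0t\}$. The rest of $\partial\Omega$ is bounded, so lemma \ref{growth} applies with $\theta=(m-2)/(2\alpha)$. Therefore
\begin{equation}\label{first}
\Lambda^\alpha\le C(1+r)^{m-2}
\end{equation}
on $(Z\cap\{t\le0\})\setminus\Omega$. If $\tau=2$, then $m-2=\tau/4$ and we are done.

Let $\tau>2$. By lemma \ref{persist}, $\rho$ is bounded on $(-\infty,0]$. Lemma \ref{feed} then gives \eqref{first} on $Z\cap\Omega$ as well. In particular, $\sigma\to0$ uniformly on $Z\cap\{t\le0\}$ as $r\to\infty$. For $B,\epsilon,\epsilon'>0$, let
\[
V=e^{-\epsilon't}\big(Br^{\tau/4}+\epsilon r^{\tau-1}\big),\qquad f=\alpha^{-1}\log V .
\]
Both exponents lie in $(0,\tau)$. By \eqref{F2} and \eqref{F3}, there are $r_1,c>0$, independent of $B,\epsilon,\epsilon'$, such that
\[
\alpha\,\PP[h-f]\le\epsilon'-c/r^2\quad\text{on }Z\cap\{t\le0,\ r\ge r_1\}.
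\]
Choose $B$ so that $\Lambda^\alpha\le Br^{\tau/4}$ for $r\le r_1$. Since $m-2<\tau-1$, \eqref{first} gives $r_\epsilon$ such that $\Lambda^\alpha<\epsilon r^{\tau-1}$ on $Z\cap\{t\le0,\ r\ge r_\epsilon\}$. Let $\epsilon'<c/r_\epsilon^2$.

If $h-f$ were positive somewhere on $Z\cap\{t\le0\}$, it would attain a positive maximum, thanks to the factor $e^{-\epsilon't}$. At the maximum we would have $r_1<r<r_\epsilon$, contradicting (B3). So $\Lambda^\alpha\le V$. Letting $\epsilon'\to0$ and then $\epsilon\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}(a)]
If $N>0$, this is theorem \ref{cyl}. Let $N\le0$. By cyclicity, for almost every $t<0$ the odd multiplicity set of $\mu_t$ is the reduced boundary $\partial^*W$ of a set $W$ of locally finite perimeter. Fix such a $t$. The set $\R^{n+1}\setminus E$ is connected and misses $Z_t$, so we may assume that it is contained in $W$.

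Outside a large ball, $W\cap E$ is the region between $\Sigma$ and the multiplicity one graph $Z_t$. By proposition \ref{decay} and \eqref{dsigma}, the height of this graph is at most $Cr^{\gamma+\tau/4}$. Since $w\le Cd$, for $s\ge1$ we get
\[
\int_{W\cap E\cap\{s\le r\le2s\}}w\,dx\le Cs^{n+2\gamma+\tau/2}=Cs^{2-\tau/2}\le Cs .
\]
Let $G=e^{-r^2/(4R^2)}$ with $R\ge1$. Summing over dyadic $s$ gives $\int_{W\cap E}wG\,dx\le CR$.

Let $\nu_W$ be the outer normal of $W$. We apply the divergence theorem to $G\nu$ on $W\cap E$. Since $\operatorname{div}\nu=0$ and $\nu\cdot\nabla G=-wG/(2R^2)$, we obtain
\[
\int_{\partial^*W}G\,\nu\cdot\nu_W=\int_\Sigma G-\frac1{2R^2}\int_{W\cap E}wG\,dx\ge\int_\Sigma G-\frac CR .
\]
On the other hand, the entropy of $\M$ is $\Theta$, so $\int G\,d\mu_t\le\int_\Sigma G$. Hence
\[
\int G\,d\mu_t-\int_{\partial^*W}G\,\nu\cdot\nu_W\le\frac CR .
\]
The left side is the integral of $G$ against a nonnegative measure which does not depend on $R$. Letting $R\to\infty$ shows that this measure vanishes. That is, $\mu_t=[\partial^*W]$, and $\nu_W=\nu$ almost everywhere.

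It follows that, in $E$, the characteristic function of $W$ is constant along the leaves and nonincreasing in $\Lambda$. Thus $\mu_t=[\lambda(t)S]$ for some $\lambda(t)>0$. This holds for almost every $t<0$. In particular $\vec H=0$, and Brakke's inequality gives $\mu_{t'}\le\mu_t$ for $t<t'<0$. Since distinct leaves are disjoint, $\lambda(t)$ is constant, and $\mu_t=[\lambda S]$ for all $t<0$.
\end{proof}

\section{Uniqueness on a non-minimizing side}\label{sec:non}

In this section we prove theorem \ref{main}(b), and then the two corollaries. Let $k=0$, and suppose that $\Sigma$ does not minimize area in $\overline E$. By \cite[Theorem 1.1]{Di}, there is a smooth self-expander $\Gamma\subset E$, asymptotic to $\Sigma$, such that the hypersurfaces $\sqrt t\,\Gamma$, $t>0$, foliate $E$. As $t\to0$ they converge to $\Sigma$, smoothly away from the origin. Define $\theta=t$ on $\sqrt t\,\Gamma$, and $\theta=0$ on $\Sigma$.

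\begin{lemma}\label{expander}
Let $\M$ satisfy (A1) and (A2), and let $t_0<t<T$.
\begin{enumerate}[label=(\roman*)]
\item If $Z_{t_0}\subset\Sigma$, then $\theta\le t-t_0$ on $Z_t$.
\item If $Z_{t_0}\cap\Sigma=\emptyset$, then $\theta\ge t-t_0$ on $Z_t$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma \ref{expander}]
We begin with a comparison principle. Let $s$ be the signed distance to a flow $N_t$, $t_1\le t\le t_2$, and suppose that $s\le0$ on $Z_{t_1}$. Suppose also that near every point of $Z$ where $s\ge0$, the function $s$ is smooth, with
\begin{equation}\label{tube}
s\le\tfrac12,\qquad |D^2s|\le C,\qquad |s_t-\Delta s|\le C|s| .
\end{equation}
We claim that $s\le0$ on $Z$ for $t_1\le t\le t_2$. Let $g=\epsilon e^{C_1(t-t_1)}\sqrt{1+r^2}$. If $s-g$ does not stay negative on $Z$, it has a first zero. There $\n=\nabla s+O(g)$ and $|D^2g|\le Cg$, so $\PP[s-g]\le(C-C_1)g$. For large $C_1$ this contradicts (B3). Letting $\epsilon\to0$ proves the claim.

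For (i), take $N_t=\sqrt{t-t_0+\delta}\,\Gamma$ with $\delta>0$, and let $s$ be positive on the side away from $\Sigma$. On bounded time intervals, $N_t$ has bounded curvature and a uniform tubular neighborhood. By comparison with shrinking spheres, $Z_t$ lies within distance $\sqrt{2n(t-t_1)}$ of $Z_{t_1}$. So \eqref{tube} holds on successive time intervals of a fixed short length. We iterate the claim and then let $\delta\to0$.

For (ii), take $N_t=\sqrt{t-t_0}\,\Gamma$, and let $s$ be positive on the side containing $\Sigma$. For a short time after $t_0$, the set $Z_t$ avoids a fixed ball about the origin. Outside a smaller ball, $N_t$ has bounded geometry down to $t=t_0$. By (A2), the claim applies on a short initial time interval. After that we continue as in (i).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}(b)]
If $Z$ never meets $\Sigma$, then lemma \ref{expander}(ii) with $t_0\to-\infty$ shows that $Z$ is empty, contrary to (A1). Let $T_*$ be the supremum of the times at which $Z$ meets $\Sigma$. By proposition \ref{rigid}, $\mu_t=[\Sigma]$ for $t<T_*$.

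Suppose that $T_*<T$. Then $Z_{T_*}\subset\Sigma$. Apply lemma \ref{expander}(i) with $t_0=T_*$, and (ii) with $t_0\searrow T_*$. This gives $Z_t\subset\sqrt{t-T_*}\,\Gamma$ for $t>T_*$. The regular points of $\Sigma$ have density one at time $T_*$, so the flow continues smoothly near them with multiplicity one. Now (B4) finishes the proof.
\end{proof}

\begin{proof}[Proof of corollary \ref{park}]
The entropy of the flow is at most $\Theta$. This follows from the localized monotonicity formula as in \cite[Lemma 3.1]{P}, whose proof does not use the form of the cone. So theorem \ref{main} applies. The only flows in its conclusion which are smooth at all times are the leaves.
\end{proof}

\begin{proof}[Proof of corollary \ref{reg}]
Let $C$ exceed the supremum of $r|A|$ over $\Sigma$ and $S$. If the statement fails, there are flows and offending points $(x_i,y_i,t_i)$ with $|x_i|\to0$. Translate $(0,y_i,t_i)$ to the origin and rescale by $1/|x_i|$. By (B1), a subsequence converges to a flow defined for all times, with entropy at most $2\Theta-\epsilon$, whose support contains a limit point with $r=1$. This flow satisfies (A1)--(A3), so it is the cone or a leaf with multiplicity one. By (B1) again, the convergence is smooth near the limit point, which is a contradiction.
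\end{proof}

\section{Construction and analysis of barriers}\label{sec:bar}

In this section we prove lemmas \ref{formula} and \ref{psi}. Only the properties of the foliation listed in section \ref{sec:cone} are used.

\begin{proof}[Proof of lemma \ref{formula}]
Since $x\cdot\nabla h=1$, we have $\nabla h=\nu/w$. Differentiating and using \eqref{leaf}, for $e\perp\nu$ we find
\[
D^2h(\nu,\nu)=-\frac b{w^2},\qquad D^2h(e,\nu)=-\frac{e\cdot\nabla w}{w^2},\qquad |D^2h(e,e)|\le\frac{C|e|^2}{rw}.
\]
The leaves are minimal. Hence $\Delta h=D^2h(\nu,\nu)$, and $\Delta_{\rm leaf}f=\Delta f-D^2f(\nu,\nu)$.

Suppose that $q\le\frac12$. The vector $\n$ for $h-f$ is the normalization of $\nu-w\nabla f$. Write $\n=a\nu+e$ with $e\perp\nu$. Then $a=1+O(q)$, $e=-(1+O(q))\,w\nabla^Tf$, and $1-a^2=|e|^2$. Therefore
\begin{align*}
\Delta h-D^2h(\n,\n)&=-\frac{b|e|^2}{w^2}+\frac{2a\,e\cdot\nabla w}{w^2}-D^2h(e,e)\\
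&=-b|\nabla^Tf|^2-2\nabla^T\log w\cdot\nabla^Tf+O\Big(\big(q+\tfrac wr\big)|\nabla f|^2\Big).
\end{align*}
Here we used $q|\nabla f|/r=(w/r)|\nabla f|^2$. Also
\[
\Delta f-D^2f(\n,\n)=\Delta_{\rm leaf}f+O(q|D^2f|).
\]
Subtracting the first identity from the second gives \eqref{F1}.

If $q>\frac12$, then $1/r\le1/w\le2|\nabla f|$, and so $|D^2h|\le C|\nabla f|^2$. For any $|\n|\le1$, every term of \eqref{F1} other than $f_t$ is then $O(|\nabla f|^2+|D^2f|)$. So \eqref{F1} holds in this case too, including where $\nabla(h-f)=0$.

If $f=\alpha^{-1}\log V$, then
\[
\alpha\big(\D f+b|\nabla^Tf|^2\big)=\frac{\D V}V+\Big(\frac b\alpha-1\Big)\frac{|\nabla^TV|^2}{V^2}.
\]
Moreover $|\nabla f|\le\vartheta/r$, $|D^2f|\le C\vartheta/r^2$, and $q\le\vartheta w/r$. Thus \eqref{F2} follows from \eqref{F1}.

Finally, on a leaf we have $\Delta_{\rm leaf}r^2=2n$ and $|\nabla^Tr|^2=1-w^2/r^2$, so
\[
\D r^\beta=\beta r^{\beta-2}\Big(n+(\beta-2)\big(1-w^2/r^2\big)+2(1-b)\Big).
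\]
Since $n+2(1-\alpha)=N$, this is \eqref{F3}.
\end{proof}

\begin{proof}[Proof of lemma \ref{psi}]
We first define $\psi$ on $S$. By \eqref{F3}, there is $R_0\ge1$ such that $\D r^m\ge cr^{m-2}$ on $S\cap\{r\ge R_0\}$. The operator $\D$ has no zeroth order term. So we can solve the Dirichlet problem $\D\chi=1$ on a smooth bounded domain of $S$ containing $S\cap\{r\le4R_0\}$.

For small $\epsilon>0$, the function $\chi_1=(2R_0)^m+\epsilon\chi$ is larger than $r^m+2\epsilon$ where $r\le R_0$, and smaller than $r^m-2\epsilon$ where $3R_0\le r\le4R_0$. Let $\phi$ be a smooth, even, convex function with $\phi(s)=|s|$ for $|s|\ge1$. Define
\[
\psi=\frac{\chi_1+r^m}2+\epsilon\,\phi\Big(\frac{\chi_1-r^m}{2\epsilon}\Big)\quad\text{for }r\le4R_0,\qquad \psi=r^m\quad\text{for }r\ge3R_0 .
\]
Then $\psi$ is smooth, $\psi\ge r^m$, and $\psi=\chi_1$ where $r\le R_0$. For $R_0\le r\le4R_0$, convexity gives
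\[
\D\psi\ge\frac{1+\phi'}2\,\D\chi_1+\frac{1-\phi'}2\,\D r^m>0 .
\]
Thus $\D\psi\ge cr^{m-2}$ on $S$.

Extend $\psi$ to $E$ by $\psi(\lambda x)=\lambda^m\psi(x)$ for $x\in S$. The inequalities for $\psi$ and $\D\psi$ hold on every leaf by scaling. The extension equals $r^m$ where $\sigma\le1/(3R_0)$, and $\{\sigma\ge1/(3R_0)\}$ is a cone over a compact subset of $E\cap\mathbf S^n$. This gives the derivative bounds.
\end{proof}

\end{document}
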